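\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}{\smallsetminus}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Itop}{I_{\mathrm{top}}}
\newcommand{\nmax}{n_{\max}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
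\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The number of generators for forms of a finite-dimensional algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite-dimensional algebra, of any kind, over a field of characteristic $0$. We show that the largest number of generators required by a form of $A$ over a noetherian ring of Krull dimension $d$ is $d/\kappa(A)+o(d)$. Here $\kappa(A)$ is an explicit positive integer, or $\infty$, read off from the diagonalizable groups of automorphisms of $A$. This closes the gap between the slopes of the upper and lower bounds of First, Reichstein and Williams, for every algebra. In general neither bound has the correct slope. As an application of the method, the square of an invertible module of order $4$ can be generated by $d/2+o(d)$ elements, and this is optimal. The upper bound rests on a motivic version of the Hopkins--Smith vanishing curve.
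\end{abstract}
\maketitle

\section{Introduction}

Fix a field $k$ of characteristic $0$, with algebraic closure $\bar k$. A \emph{ring} will mean a commutative noetherian $k$-algebra. An \emph{algebra} is a module equipped with any family of multilinear operations, constants included. Associative, Lie and Jordan algebras are all allowed, as are algebras with involution.

Let $A$ be a $k$-algebra of finite dimension $n$, and put $\bar A=A\otimes_k\bar k$. A \emph{form} of $A$ over a ring $R$ is an $R$-algebra that becomes isomorphic to $A\otimes_kR$ after a faithfully flat extension. For instance, the forms of $\Mat_{s\times s}(k)$ are the Azumaya algebras of degree $s$. This paper is concerned with the function
\[
\gamma_A(d)=\min\{r : \text{every form of $A$ over every ring of dimension $\le d$ is generated by $r$ elements}\}.
\]

First and Reichstein \cite{FR17} extended Forster's bound for modules by showing that $\gamma_A(d)\le d+O(1)$. The best general estimates known to us are the following, in which $\nmax$ is the largest dimension of a proper subalgebra of $\bar A$.

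\begin{theorem}[Theorems 1.3 and 1.4 of \cite{FRW22}]\label{th:FRW}
A form of $A$ over a $d$-dimensional ring of finite type can be generated by $\lfloor d/(n-\nmax)\rfloor+\nmax+1$ elements. If $\Aut(A)$ is not unipotent, then $\gamma_A(d)\ge d/(2n)-O(1)$.
\end{theorem}

The two slopes differ by a factor of at least $2$, and the gap has been studied one family of algebras at a time. For Azumaya algebras of degree $s$, the topology of the spaces of generators gives a lower bound of slope $1/(2s-2)$, against an upper bound of slope $1/(s-1)$. This is \cite[Theorem 1.5]{FRW22} when $s>2$, and is due to Gant and Williams \cite{GW22} when $s=2$. Unitary involutions are treated in \cite{CF24}. The slope $1$ is attained by \'etale algebras over $\mathbb R$ \cite{SW21}, and by torsion line bundles over any field \cite{FFR24}.

We determine the slope for every $A$. Call a finitely generated abelian group $M$ \emph{primary} if its torsion subgroup is a $p$-group for some prime $p$. In that case, put $\ell(0)=\infty$ and
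\[
\ell(\psi)=\#\{\chi\in M\sm pM : p^j\chi=\psi\text{ for some }j\ge0\}\qquad\text{for }0\ne\psi\in M.
\]
This is a positive integer. If $M$ is torsion-free it equals $1$, whichever $p$ is used. A diagonalizable group $H$ over $\bar k$ is \emph{primary} if its character group is. If a representation $W$ of $H$ is the sum of the characters $\psi_1,\dots,\psi_\rho$, put $\ell_H(W)=\sum_i\ell(\psi_i)$. Finally, define
\[
\kappa(A)=\min\ell_H(\bar A/A')\in\{1,2,\dots,\infty\},
\]
where $A'$ ranges over the proper subalgebras of $\bar A$, and $H$ over the primary diagonalizable subgroups of $\Aut(\bar A)$ that preserve $A'$.

\begin{theorem}\label{th:main}
For every finite-dimensional $k$-algebra $A$,
\[
\lim_{d\to\infty}\frac{\gamma_A(d)}{d}=\frac1{\kappa(A)}.
\]
Moreover, for each $d$ there is a smooth finite type $k$-algebra of dimension at most $d$ carrying a form of $A$ that requires at least $(d-n)/\kappa(A)$ generators.
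\end{theorem}

In particular, a nonzero slope is always the reciprocal of an integer, and the slope is the same for smooth affine varieties as for arbitrary noetherian rings. If $\Aut(A)$ is not unipotent, then $\bar A$ has an automorphism of prime order. Taking $A'$ to be its fixed subalgebra, we see that
\[
n-\nmax\le\kappa(A)\le n.
\]
So the lower bound of Theorem \ref{th:FRW} never has the correct slope. For the upper bound there is a criterion.

\begin{corollary}\label{cor:criterion}
Suppose $\bar A$ has a proper subalgebra. The following are equivalent:
\begin{enumerate}
\item $\gamma_A(d)=d/(n-\nmax)+O(1)$;
\item $\gamma_A(d)=d/(n-\nmax)+o(d)$;
\item for some prime $p$, some elementary abelian $p$-subgroup of $\Aut(\bar A)$ preserves a subalgebra $A'$ of dimension $\nmax$ and fixes no nonzero vector of $\bar A/A'$.
\end{enumerate}
\end{corollary}

The criterion holds for the familiar simple algebras (Example \ref{ex:classical}). For instance, $\gamma_A(d)$ is $d/2+O(1)$ for the octonions and $d/57+O(1)$ for the Lie algebra $E_8$. It fails for the $5$-dimensional algebra of Example \ref{ex:exotic}. There $n-\nmax=1$, elementary abelian groups account only for the slope $1/3$, and the true slope is $1/2$.

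\subsection*{Applications to projective modules}

We deduce Theorem \ref{th:main} from a statement about vector bundles, whose simplest case is of independent interest. Let $W\ne0$ be a representation of a linear algebraic $k$-group $G$. A $G$-torsor $T$ over a ring twists $W$ into a projective module ${}^TW$. Let $u_W(d)$ be the least $r$ such that $({}^TW)^{\oplus r}$ has a unimodular element for every $T$ over every ring of dimension at most $d$. Let $\kappa(W)$ be the minimum of $\ell_H(W)$ over the primary diagonalizable subgroups $H\subset G_{\bar k}$.

\begin{theorem}\label{th:modules}
The ratio $u_W(d)/d$ tends to $1/\kappa(W)$ as $d\to\infty$.
\end{theorem}

Serre's splitting theorem gives the slope $1/\dim W$, so Theorem \ref{th:modules} says exactly how much is gained, asymptotically, from a reduction of the structure group.

\begin{corollary}\label{cor:line}
Let $p$ be a prime and $0\le b<a$. Let $\mathcal L$ range over the invertible modules of order dividing $p^a$ over rings of dimension at most $d$. The largest number of generators required by $\mathcal L^{\otimes p^b}$ is $d/p^b+o(d)$.
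\end{corollary}

\subsection*{Methods and related work}

The lower bounds of \cite{FRW22,GW22} use singular cohomology, which vanishes on an affine variety above half its real dimension. We use the Euler class in algebraic cobordism instead; Chow groups were used for a similar purpose in \cite{Wil18,FFR24}. The numbers $\ell(\psi)$ appear as orders of vanishing in Drinfeld's rings of level structures \cite{Dri74}. To keep the Euler class nonzero on an affine variety of small dimension, we adapt Mohan Kumar's device of removing a hypersurface over $k(t)$ \cite{MK85}; compare \cite[Section 5]{FFR24}.

Most of the work lies in showing that this obstruction is asymptotically the only one. When $\kappa(A)>n-\nmax$, general position arguments do not produce enough generators, and we obtain them from the nilpotence theorem \cite{DHS88}. That theorem fails in motivic homotopy theory, where the Hopf map is not nilpotent. Theorem \ref{th:vanishing} shows that a quantitative form of it nonetheless holds for maps out of spectra assembled from varieties of bounded dimension. Its proof uses Levine's comparison theorem \cite{Lev14}; see \cite{GI17} for a related comparison of motivic and classical stable stems.

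The factor $p^b$ in Corollary \ref{cor:line} has a topological precedent in the Borsuk--Ulam theorems for cyclic $p$-groups of Stolz \cite{Sto89}, Meyer \cite{Mey98} and Crabb \cite{Cra22}. Formal group laws entered that subject in \cite{MN72}, and recent asymptotic results on maps involving representation spheres can be found in \cite{BHLM26}. We do not use these results. We do not know whether the error $o(d)$ in Theorem \ref{th:main} is always bounded, and we do not treat positive characteristic.

\section{Preliminaries}

We use the following conventions.
\begin{itemize}
\item A \emph{variety} is a reduced quasiprojective scheme over a field. The empty set has infinite codimension.
\item $G$ is a linear algebraic $k$-group. A \emph{$G$-variety} is required to carry an ample $G$-linearized line bundle. A morphism $\Spec R\to[Y/G]$ consists of a $G$-torsor $T$ over $R$ and an equivariant map $T\to Y$.
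\item A \emph{stratification} is a chain $Y=Y_0\supset\dots\supset Y_m=\emptyset$ of closed subvarieties. Its $m$ \emph{strata} are the varieties $Y_i\sm Y_{i+1}$.
\item If $P$ is a vector bundle, then $P^r$ is the direct sum of $r$ copies of $P$, and $P^\circ$ is the complement of the zero section.
\item A \emph{Jouanolou device} for a variety $X$ is an affine variety $J$ that is a torsor over $X$ under a vector bundle. One always exists, and every map from an affine scheme to $X$ lifts to $J$.
\end{itemize}

In a primary group $M$, a nonzero element lies in $p^jM$ for only finitely many $j$, and the exponent $j$ in the definition of $\ell(\psi)$ is determined by $\chi$ and $\psi$. Hence $\ell$ is determined recursively by
\begin{equation}\label{eq:recursion}
\ell(\psi)=1\quad\text{if }\psi\notin pM,\qquad\qquad
\ell(p\chi)=\sum_{\zeta\in M[p]}\ell(\chi-\zeta)\quad\text{if }p\chi\ne0.
\end{equation}

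Let $Y$ be a $G$-variety and $Q$ a $G$-vector bundle on $Y$ whose rank is everywhere positive. Define
\[
\kappa(Y,Q)=\min\ell_H(Q_x),
\]
where $x\in Y(\bar k)$ and $H\subset G_{\bar k}$ is a primary diagonalizable subgroup fixing $x$. The main example has $G=\Aut(A)$. Let $Y_A$ be the variety of proper subalgebras of $A$, which is closed in a disjoint union of Grassmannians, and let $Q_A$ be the tautological quotient bundle. Then $\kappa(Y_A,Q_A)=\kappa(A)$.

\begin{definition}
A pair $(r,c)$ of positive integers is \emph{admissible} for $(Y,Q)$ if there are a representation $V$ of $G$ and an invariant closed subset $Z\subset V$ of codimension at least $c$ with the following property. For every ring $R$ and every morphism
\[
\Spec R\to[(Y\times(V\sm Z))/G],
\]
the pullback of $Q^r$ has a nowhere vanishing section. We call $(V,Z)$ a \emph{witness}.
\end{definition}

All our upper bounds come from the next statement, which is proved in Section \ref{sec:general}.

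\begin{theorem}\label{th:admissible}
If $0<\lambda<\kappa(Y,Q)$, then there is an admissible pair $(r,c)$ with $c>\lambda r$.
\end{theorem}

\section{Reduction to a linear problem}

The first lemma is an easy relative of the avoidance theorem of \cite[Section 2]{GLL15}. For rings of finite type it is in \cite{FRW22}.

\begin{lemma}\label{lem:avoid}
Let $Z$ be an invariant closed subset of codimension at least $c$ in a representation $V$. If $\dim R<c$, then every $G$-torsor $T$ over $R$ admits an equivariant map to $V\sm Z$.
\end{lemma}
\begin{proof}
We need a section of the vector bundle ${}^TV$ that avoids the twist of $Z$. Choose a surjection $R^N\to{}^TV$, and let $Z_0\subset\A^N_R$ be the preimage of this twist. Its fibres have dimension at most $N-c$, so $\dim Z_0\le\dim R+N-c<N$. Since $k$ is infinite, there is $a_1\in k$ such that the hyperplane $t_1=a_1$ contains no component of $Z_0$. Intersecting with it lowers the dimension. Doing this for each coordinate in turn gives a section $(a_1,\dots,a_N)$ disjoint from $Z_0$.
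\end{proof}

The next two arguments follow the pattern of Forster's induction, as in \cite{FR17}. Both use the following remark: if the sum of two upper semicontinuous integer-valued functions is constant, then each is locally constant.

\begin{lemma}\label{lem:strata}
Suppose $Y$ has an invariant stratification with $m$ strata, and $(r,c)$ is admissible for each of them. Then $((L+m-1)r,Lc)$ is admissible for $Y$, for every $L\ge1$. In particular, multiples of admissible pairs are admissible.
\end{lemma}
\begin{proof}
By taking a direct sum of representations, we may use the same witness $(V,Z)$ for all strata. Consider a morphism $\Spec R\to[(Y\times(V^L\sm Z^L))/G]$, with components $v_1,\dots,v_L$ in the copies of $V$. For $x\in\Spec R$, let $\alpha(x)\in\{0,\dots,L-1\}$ be the largest $i$ such that $v_1,\dots,v_i$ all lie in $Z$ at $x$. Let $\beta(x)\in\{0,\dots,m-1\}$ be the index of the stratum to which $x$ maps. Both functions are upper semicontinuous.

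Let $F\subset\Spec R$ be closed and nonempty, and let $S$ be the reduced closed subscheme of $F$ on which $\alpha+\beta$ is largest. On each connected component of $S$, the functions $\alpha$ and $\beta$ are constant. There the torsor, being reduced, maps to a single stratum, and $v_{\alpha+1}$ avoids $Z$. So $Q^r$ has a nowhere vanishing section on $S$. Extend it to $\Spec R$, and replace $F$ by its intersection with the zero locus of the extension. This lowers the maximum of $\alpha+\beta$ on $F$. Starting from $F=\Spec R$, we reach the empty set in at most $L+m-1$ steps.
\end{proof}

\begin{proposition}\label{pr:linear}
If $(r,c)$ is admissible for $(Y_A,Q_A)$, then $\gamma_A(d)\le r(\lfloor d/c\rfloor+n)$ for all $d$.
\end{proposition}
\begin{proof}
Let $B$ be a form of $A$ over a ring $R$ of dimension at most $d$. Then $B={}^TA$ for an $\Aut(A)$-torsor $T$. Let $(V,Z)$ be a witness and put $L=\lfloor d/c\rfloor+1$. By Lemma \ref{lem:avoid}, there is an equivariant map $T\to V^L\sm Z^L$. Define $\alpha$ from it as in the last proof.

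Suppose some elements of $B$ have been chosen, and let $C$ be the subalgebra they generate. Let $\beta(x)$ be the dimension of the fibre of the module $B/C$ at $x$. This function is upper semicontinuous. If the closed set $F=\{\beta>0\}$ is empty, then $C=B$. Otherwise, let $S$ be the reduced closed subscheme of $F$ on which $\alpha+\beta$ is largest. Both $\alpha$ and $\beta$ are locally constant on $S$, so $(B/C)|_S$ is a vector bundle. The image of $C$ in $B|_S$ is therefore a subbundle, and it is a subalgebra. Since $T|_S$ is reduced, this defines a map $S\to[Y_A/G]$ under which $Q_A$ pulls back to $(B/C)|_S$.

As $v_{\alpha+1}$ avoids $Z$ on each component of $S$, there are $r$ sections of $(B/C)|_S$ with no common zero. Lift them to $B$ and add them to the chosen elements. Then $\beta$ decreases at every point of $S$ and increases nowhere, so the maximum of $\alpha+\beta$ on $F$ decreases. This maximum lies between $1$ and $L-1+n$ as long as $F$ is nonempty. Starting with no elements, we finish in at most $L-1+n$ steps.
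\end{proof}

\begin{lemma}\label{lem:galois}
Let $k'/k$ be a Galois extension of degree $m$. If $(r,c)$ is admissible for $(Y,Q)$ over $k'$, then $(mr,mc)$ is admissible over $k$.
\end{lemma}
\begin{proof}
Let $(V',Z')$ be a witness over $k'$, and let $(V,Z)$ be its Weil restriction. Over $k'$, the set $Z$ is the product of the $m$ conjugates of $Z'$, so it has codimension at least $mc$.

Take a map $\Spec R\to[(Y\times(V\sm Z))/G]$ and put $R'=R\otimes_kk'$. Let $\mathfrak a\subset R'$ be the ideal of the locus where the $V'$-component lies in $Z'$. The conjugates of $\mathfrak a$ generate $R'$, so $1=\sum_\sigma\sigma(f_\sigma)$ with $f_\sigma\in\mathfrak a$. The element $f=\sum_\sigma f_\sigma\in\mathfrak a$ has trace $m$. Hence every point of $\Spec R$ has a preimage at which $f\ne0$.

The bundle $Q^r$ has a nowhere vanishing section over $R'[1/f]$. After multiplication by a power of $f$, this section extends over $R'$. Its $m$ coordinates with respect to a basis of $k'/k$ are sections of $Q^r$ over $R$ with no common zero.
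\end{proof}

\section{Formal group laws}\label{sec:fgl}

Let $\LL$ be the Lazard ring, and write $[a](t)$ for the $a$-series of its universal formal group law. Put
\[
\Lambda=\Z^h,\qquad\mathcal R=\LL[[x_1,\dots,x_h]],\qquad\mathfrak I=(x_1,\dots,x_h).
\]
For $\chi\in\Lambda$, let $x_\chi\in\mathfrak I$ be the formal sum of the elements $[\chi_i](x_i)$. Then
\begin{equation}\label{eq:fgl}
x_\chi\equiv\sum_i\chi_ix_i\pmod{\mathfrak I^2},\qquad\qquad x_\chi-x_{\chi'}=(\text{unit})\cdot x_{\chi-\chi'}.
\end{equation}
The two propositions of this section bound the order of vanishing of $x_\psi$ from either side.

\begin{proposition}\label{pr:integral}
Let $K\subset\Lambda$ be a subgroup, let $\psi_1,\dots,\psi_\rho\in\Lambda$, and let $\kappa$ be a positive integer. Suppose that $\sum_i\ell(\psi_i)\ge\kappa$ in every primary quotient of $\Lambda/K$. Then $e=\prod_ix_{\psi_i}$ satisfies an equation
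\[
e^m+a_1e^{m-1}+\dots+a_m=0,\qquad a_i\in\mathfrak I^{\kappa i},
\]
in the ring $\mathcal R/(x_\theta:\theta\in K)$.
\end{proposition}
\begin{proof}
We use the valuative criterion for integral dependence on an ideal \cite[Proposition 1.1.5 and Theorem 6.8.3]{HuS06}. Let $\phi$ be a homomorphism from $\mathcal R$ to a valuation ring, with $\phi(x_\theta)=0$ for $\theta\in K$. Write $v(a)$ for the valuation of $\phi(a)$, and put $\mu=\min_iv(x_i)$. We must show that $v(e)\ge\kappa\mu$. We may assume that $\mu>0$ and $\phi(e)\ne0$.

By \eqref{eq:fgl}, the set $K'=\{\chi:\phi(x_\chi)=0\}$ is a subgroup containing $K$, and $\chi\mapsto\phi(x_\chi)$ is a well-defined injective function on $M=\Lambda/K'$. The $\psi_i$ are nonzero in $M$. If $M$ is torsion-free, then $\rho\ge\kappa$ and we are done.

Otherwise, let $\zeta\in M$ have prime order $p$. Since $[p](t)=t(p+t\,g(t))$ for a power series $g$, and $\phi(x_\zeta)\ne0$, we get $v(p)\ge v(x_\zeta)>0$. This can hold for only one prime, so $M$ is primary.

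Choose lifts $\zeta_1,\dots,\zeta_q\in\Lambda$ of the elements of $M[p]$. Dividing successively by the $t-x_{\zeta_i}$, we may write
\[
[p](t)=f(t)+f_1(t)\prod_{i=1}^q(t-x_{\zeta_i}),
\]
where $f_1\in\mathcal R[[t]]$ and $f\in\mathcal R[t]$ has degree less than $q$. The polynomial $\phi(f)$ vanishes at the $q$ distinct elements $\phi(x_{\zeta_i})$, so it is zero. Substituting $t=x_\chi$ and using \eqref{eq:fgl} gives
\[
v(x_{p\chi})\ge\sum_{\zeta\in M[p]}v(x_{\chi-\zeta}).
\]
By \eqref{eq:recursion} and induction, $v(x_\psi)\ge\ell(\psi)\mu$ for every nonzero $\psi\in M$. Now sum over the $\psi_i$.
\end{proof}

\begin{proposition}\label{pr:drinfeld}
Let $M=\Z/p^{a_1}\oplus\dots\oplus\Z/p^{a_m}\oplus\Z^{h-m}$, with $m\ge1$ and all $a_i\ge1$. There are a regular local ring $\mathcal D$ with residue field $\mathbb F_p$ and a homomorphism $\mathcal R\to\mathcal D$ such that, in $\mathcal D$:
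\begin{enumerate}
\item $x_1,\dots,x_h$ is a regular system of parameters;
\item $[p^{a_i}](x_i)=0$ for $i\le m$, so that $x_\psi$ is defined for $\psi\in M$;
\item $\ord(x_\psi)=\ell(\psi)$, where $\ord$ is the valuation defined by the powers of the maximal ideal.
\end{enumerate}
\end{proposition}
\begin{proof}
The argument for regularity is Drinfeld's \cite[Section 4]{Dri74}. Let $\mathcal O=\Z_p[[u_1,\dots,u_{m-1}]]$ carry the Lubin--Tate universal deformation of a formal group law of height $m$ over $\mathbb F_p$. The maximal ideal of $\mathcal O$ is generated by the coefficients of $t^i$ in $[p](t)$ for $i<p^m$. The points of order dividing $p^a$, in an algebraic closure of the fraction field, form a group isomorphic to $(\Z/p^a)^m$.

Choose such points $x_1,\dots,x_m$ so as to embed the torsion subgroup of $M$. The ring $\mathcal D_0=\mathcal O[x_1,\dots,x_m]$ is a domain finite over $\mathcal O$. It is therefore complete and local of dimension $m$, and the $x_i$ lie in its maximal ideal. By Weierstrass preparation,
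\begin{equation}\label{eq:weierstrass}
[p](t)=(\text{unit})\cdot\prod_{\zeta\in M[p]}(t-x_\zeta)\qquad\text{in }\mathcal D_0[[t]].
\end{equation}
Modulo $(x_1,\dots,x_m)$, the right side is divisible by $t^{p^m}$. So the $x_i$ generate the maximal ideal of $\mathcal D_0$, which is therefore regular. Put $\mathcal D=\mathcal D_0[[x_{m+1},\dots,x_h]]$. This gives (1) and (2).

By \eqref{eq:fgl} and \eqref{eq:weierstrass}, the function $\psi\mapsto\ord(x_\psi)$ satisfies \eqref{eq:recursion}. This gives (3).
\end{proof}

\section{The lower bound}

Let $\Omega^*$ be the algebraic cobordism of Levine and Morel. We use these facts from \cite{LM07}, valid over any field $F$ of characteristic $0$. One has $\Omega^*(\Spec F)=\LL$, and the class of a finite extension of $F$ is its degree. The theory is generated by classes of projective maps from smooth varieties. It satisfies the projective bundle formula, homotopy invariance and the right exact localization sequence. The top Chern class of a bundle with a nowhere vanishing section is zero.

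\begin{proposition}\label{pr:lower}
Suppose $k$ is algebraically closed. Let $H$ be a primary diagonalizable group whose character group $M$ can be generated by $h$ elements. Let $W\ne0$ be a representation with $\kappa=\ell_H(W)<\infty$. For every $r\ge1$, there is an $H$-torsor $T$ over a smooth affine $k$-variety of dimension at most $\kappa r+h+1$ such that $({}^TW)^r$ has no nowhere vanishing section.
\end{proposition}
\begin{proof}
If $H$ is a torus, replace it by its $p$-torsion subgroup for a large prime $p$. This does not change $\ell_H(W)$. After decreasing $h$, we may then take $M$ to be as in Proposition \ref{pr:drinfeld}. Let $e\in\mathcal D$ be the product of the $x_\psi$ over the weights $\psi$ of $W$, and put $s=\kappa r$.

Since $\ord(e^r)=s$, we can write $e^r=\sum_{|\beta|=s}c_\beta x^\beta$ with some coefficient $c_\alpha$ a unit. Modulo the ideal $\mathfrak a=(x_1^{\alpha_1+1},\dots,x_h^{\alpha_h+1})$, we have $e^r=c_\alpha x^\alpha$. This is nonzero, because the $x_i$ form a regular sequence. The ring $\mathcal D/\mathfrak a$ is artinian, so it is killed by some power $p^b$.

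Let $F=k(t)$ and $\mathbf P=\prod_i\mathbb P_F^{\alpha_i}$, a variety of dimension $s$. Let $\mathcal L_i$ be the pullback of $\mathcal O(1)$ from the $i$-th factor. Writing $x_i=c_1(\mathcal L_i)$, we have a ring homomorphism
\begin{equation}\label{eq:detect}
\Omega^*(\mathbf P)=\LL[x_1,\dots,x_h]/(x_1^{\alpha_1+1},\dots,x_h^{\alpha_h+1})\longrightarrow\mathcal D/\mathfrak a.
\end{equation}

We first pass to an affine open subset. Choose sections $\sigma_0,\dots,\sigma_s$ of $\bigotimes_i\mathcal L_i$ with no common zero. Let $q\ge p^bs$ be a power of $p$, and let $u=t^{1/q}$. Let $\Gamma\subset\mathbf P$ be the zero set of the norm, from $F(u)$ to $F$, of $\sum_iu^i\sigma_i$. The complement $X_1=\mathbf P\sm\Gamma$ is affine.

Let $F_1$ be the residue field of any point of $\Gamma$. Some $q$-th root $u_1$ of $t$ satisfies a nonzero polynomial of degree at most $s$ over $F_1$. By Kummer theory, $\delta=[F_1(u_1):F_1]$ divides $q$, and $u_1^\delta\in F_1$. As $q/\delta\ge p^b$, the field $F_1$ contains a copy of $F'=F(t^{1/p^b})$. Consequently any smooth irreducible variety mapping to $\Gamma$ is, by normality, an $F'$-scheme. So every class in $\Omega^*(\mathbf P)$ that comes from $\Gamma$ is a pushforward from $\mathbf P_{F'}$. The pullback $\Omega^*(\mathbf P)\to\Omega^*(\mathbf P_{F'})$ is surjective, so these pushforwards are divisible by $[F':F]=p^b$. By localization, \eqref{eq:detect} factors through $\Omega^*(X_1)$.

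Next, let $X_2\to X_1$ be the fibre product of the $(\mathcal L_i^{\otimes p^{a_i}})^\circ$ for $i\le m$. It is smooth and affine of dimension $s+m$. Localization and homotopy invariance give
\[
\Omega^*(X_2)=\Omega^*(X_1)/\bigl([p^{a_1}](x_1),\dots,[p^{a_m}](x_m)\bigr),
\]
so \eqref{eq:detect} factors through $\Omega^*(X_2)$ as well. On $X_2$, the bundles $\mathcal L_i$ and the tautological trivializations of the $\mathcal L_i^{\otimes p^{a_i}}$ define an $H$-torsor $T$. The top Chern class of $({}^TW)^r$ maps to $e^r\ne0$ in $\mathcal D/\mathfrak a$, so this bundle has no nowhere vanishing section.

Finally, spread $X_2$ and $T$ out over an open subset of $\Spec k[t]$. This gives a smooth affine $k$-variety of dimension $s+m+1$. A nowhere vanishing section on it would restrict to one on $X_2$.
\end{proof}

\section{A vanishing theorem}

In this section and the next, $k$ is an algebraically closed subfield of $\C$.

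Let $\SH(k)$ be the stable motivic homotopy $\infty$-category, with unit $\one$. We omit $\Sigma^\infty$ and write $E\{j\}=\Sigma^{2j,j}E$. Let $I$ be the fibre of the unit $\one\to\MGL$, and let $I^N$ be its $N$-th smash power. Betti realization $\Real$ is symmetric monoidal and preserves colimits. It takes $\MGL$ to $\MU$ and $H\Z$ to $H\Z$, and so it takes $I$ to the fibre $\Itop$ of $\mathbb S\to\MU$.

We need the following form of the nilpotence theorem.

\begin{theorem}[Hopkins--Smith]\label{th:HS}
For every prime $p$ and every integer $b\ge1$, there is $q\ge1$ such that the composite $\Itop^q\to\mathbb S\to\tau_{\le bq}\mathbb S_{(p)}$ is null.
\end{theorem}

This is the sublinear vanishing curve of the Adams--Novikov spectral sequence \cite[Section 3.5]{Hop02}, in the version saying that the $\MU$-exponent of $\tau_{\le m}\mathbb S_{(p)}$ is $o(m)$; see \cite{Mat18}. For orientation, we recall where it comes from. Smith's construction \cite[Appendix C]{Rav92} gives finite $p$-local spectra $K\ne0$ with even cells such that the Adams--Novikov $E_2$-term of $K\wedge W$ has a vanishing line of arbitrarily small slope, uniformly in the finite connective spectrum $W$. By \cite{HPS99} and the thick subcategory theorem \cite{HS98}, the same holds on a later page for $K=\mathbb S_{(p)}$. One takes $W$ to be a shift of the dual of a skeleton of $\Itop^q$.

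\begin{corollary}\label{cor:HS}
For every $b\ge1$, there is $q\ge1$ such that $\Itop^q\to\mathbb S$ factors through $\tau_{>bq}\mathbb S$.
\end{corollary}
\begin{proof}
The group $[\Itop^q,\tau_{\le bq}\mathbb S]$ is finitely generated, so it is enough to find one $q$ that works at every prime. If $q$ works at $p$, then so does any multiple of $q$, by taking smash powers. If $2p-3>b$, then $q=1$ works, since $\tau_{\le b}\mathbb S_{(p)}=H\Z_{(p)}$. Only finitely many primes remain.
\end{proof}

Recall that $E\in\SH(k)$ is \emph{$j$-effective} if $E\{-j\}$ lies in the localizing subcategory generated by the $S_+$ with $S$ smooth. We use these known facts.
\begin{enumerate}
\item[(a)] If $E$ is $0$-effective and $m\ge1$, then $[\Sigma^t\one,E/m]\to\pi_t(\Real E/m)$ is bijective for all $t$. This is the comparison theorem for torsion effective spectra in \cite{Lev14}.
\item[(b)] If $S$ is smooth, then $S_+$ is dualizable and its dual is $(-\dim S)$-effective. To see this, apply purity and Atiyah duality to a normal crossings compactification.
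\item[(c)] $\MGL$ is $0$-effective, and its $i$-th slice is a sum of copies of $H\Z\{i\}$. The spectrum $I^s$ is $s$-effective, and $\MGL\wedge I^s$ is a sum of spectra of the form $\Sigma^{-s}\MGL\{i\}$. See \cite{Spi10,Hoy15}.
\item[(d)] If $S$ is smooth and $a<0$, then $H^{a,w}(S;\Z/m)=0$ for every $w$. This follows from the Beilinson--Lichtenbaum conjecture, proved in \cite{Voe11}.
\item[(e)] The composite $\one_\Q\to\MGL_\Q\to H\Q$ is an equivalence, since $-1$ is a square in $k$. This is due to Morel; see \cite[Section 16.2]{CD19}.
\item[(f)] If $S$ and $S'$ are smooth and $j'>j+\dim S$, then $[S_+\{j\},S'_+\{j'\}]=0$. This follows from the stable connectivity theorem \cite{Mor05}, as $S$ has Nisnevich cohomological dimension at most $\dim S$.
\end{enumerate}

Say that $F\in\SH(k)$ has \emph{size} $(y,D)$ if it has a finite filtration whose graded pieces have the form $S_+\{j\}$, where $S$ is smooth, $j\in\Z$, $\dim S\le y$ and $j+\dim S\le D$.

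\begin{theorem}\label{th:vanishing}
Given $y\ge0$ and $\epsilon>0$, there is a constant $C_1\ge1$ with the following property. If $D\ge0$, if $F$ has size $(y,D)$, and if $N\ge\epsilon D+C_1$, then every composite $F\to I^N\to\one$ is zero.
\end{theorem}
\begin{proof}
Fix $F$ of size $(y,D)$ and an integer $m\ge1$. For $E\in\SH(k)$, let $\Phi(E)$ be the fibre of the map of mapping spectra
\[
\map(F,E/m)\longrightarrow\map(\Real F,\Real E/m).
\]
The functor $\Phi$ is exact and preserves sums, because $F$ and $\Real F$ are compact. By (a) and (b), it vanishes on $D$-effective spectra.

We claim that $\pi_t\Phi(H\Z\{i\})=0$ for all $i$ and all $t>2y$. It suffices to treat $F=S_+\{j\}$ with $\dim S\le y$. Put $w=i-j$. If $w\ge\dim S$, then $\Phi(H\Z\{i\})=0$ by (a) and (b). If $w<\dim S$, then the $t$-th homotopy groups of the two mapping spectra are
\[
H^{2w-t,w}(S;\Z/m)\qquad\text{and}\qquad H^{2w-t}(S(\C);\Z/m).
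\]
Both vanish for $t>2y$, the first by (d). This proves the claim.

By (c), the spectrum $\MGL\{i\}$ is built from a $D$-effective spectrum and finitely many slices. Hence $\pi_t\Phi(\MGL\{i\})=0$ for $t>2y$, and so $\pi_t\Phi(\MGL\wedge I^s)=0$ for $t>2y-s$. We also have $\Phi(I^s)=0$ for $s\ge D$. Descending induction along the cofibre sequences $I^{s+1}\to I^s\to\MGL\wedge I^s$ now shows that $\pi_t\Phi(I^s)=0$ for $t>2y-s$. In particular,
\begin{equation}\label{eq:inject}
[\Sigma F,I^{2y}/m]\longrightarrow[\Sigma\Real F,\Itop^{2y}/m]\quad\text{is injective for every $m$.}
\end{equation}

Choose an integer $b\ge2/\epsilon$, and take $q$ from Corollary \ref{cor:HS}. Put $j=\lceil2D/(bq)\rceil+2$ and $N_0=qj+2y$. The map $\Itop^{N_0}/m\to\Itop^{2y}/m$ factors through $(\tau_{>bq}\mathbb S)^{\wedge j}\wedge\Itop^{2y}/m$, which has no homotopy below degree $(bq+1)j\ge2D+2$. The cells of $\Sigma\Real F$ have dimension at most $2D+1$. By \eqref{eq:inject}, therefore,
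\begin{equation}\label{eq:zero}
[\Sigma F,I^{N_0}/m]\longrightarrow[\Sigma F,I^{2y}/m]\quad\text{is zero for every $m$.}
\end{equation}

Now take any map $F\to I^{N_0+1}$, and let $\xi\in[F,I^{N_0}]$ be its image. By (e), the map $I\to\one$ is rationally zero. Since $F$ is compact, $m\xi=0$ for some $m\ge1$. So $\xi$ is the Bockstein of an element of $[\Sigma F,I^{N_0}/m]$. By \eqref{eq:zero} and naturality, $\xi$ maps to zero in $[F,I^{2y}]$, and hence in $[F,\one]$. As $N_0+1\le\epsilon D+3q+2y+1$, we may take $C_1=3q+2y+1$.
\end{proof}

\section{The case of the general linear group}\label{sec:GL}

We keep the assumption on $k$, and take $G=\GL_h$. Let $Y$ be a smooth $G$-variety of pure dimension $y$, and let $Q$ have constant positive rank.

For $w\ge h$, let $\St_w\subset\Mat_{h\times w}$ be the set of matrices of rank $h$. Put
\[
\Gr_w=\St_w/G,\qquad X_w=(Y\times\St_w)/G.
\]
These are smooth varieties, and the projection $\pi\colon X_w\to\Gr_w$ is a Zariski locally trivial bundle with fibre $Y$. The bundle $Q$ descends to $X_w$, and we keep its name.

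The proof of Theorem \ref{th:admissible} in this case has three stages. We bound the support of the cobordism Euler class of $Q^r$, pass from cobordism to stable cohomotopy, and then pass from stable cohomotopy to actual sections.

\subsection*{The cobordism Euler class}

Write $e(P)$ for the top Chern class of a vector bundle $P$ in $\MGL$-cohomology.

\begin{proposition}\label{pr:support}
Let $\kappa\le\kappa(Y,Q)$ be a positive integer. There is an integer $C_2$ such that, for all $r$ and $w$, the class $e(Q^r)$ vanishes on $\pi^{-1}(\Gr_w\sm\Gamma)$ for some closed subset $\Gamma\subset\Gr_w$ of codimension at least $\kappa r-C_2$.
\end{proposition}
\begin{proof}
Let $\Delta\subset G$ be the diagonal torus. Its characters define line bundles on $\St_w/\Delta$, and we identify its character group with $\Lambda=\Z^h$ so that the basis vectors give globally generated bundles. For a smooth $\Delta$-variety $Y'$, put
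\[
\mathcal A(Y')=\bigoplus_i\MGL^{2i,i}\bigl((Y'\times\St_w)/\Delta\bigr).
\]
First Chern classes are nilpotent, so $\mathcal A(Y')$ is a commutative algebra over the ring $\mathcal R$ of Section \ref{sec:fgl}. The element $x_\chi$ acts as the first Chern class of the bundle defined by $\chi$.

There is a $\Delta$-invariant stratification of $Y$ whose strata $Y'$ are smooth and irreducible and have two further properties:
\begin{itemize}
\item $Q|_{Y'}$ has a basis of eigensections;
\item if $H$ is the kernel of the action on $Y'$, and $K\subset\Lambda$ is the group of characters trivial on $H$, then each element of $K$ is the weight of an invertible function on $Y'$.
\end{itemize}
Indeed, by Sumihiro's theorem any nonempty $\Delta$-variety has a smooth irreducible invariant affine open subset. The weights of its coordinate ring generate the corresponding group $K$, and $Q$ is generated there by eigensections. Both properties hold after shrinking, and we conclude by noetherian induction.

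In $\mathcal A(Y')$, we have $x_\theta=0$ for $\theta\in K$, and $e=e(Q)$ is a product $\prod_ix_{\psi_i}$, where the $\psi_i$ restrict to the weights of $H$ on the fibres of $Q|_{Y'}$. Quotients of $\Lambda/K$ correspond to subgroups of $H$, so the hypothesis of Proposition \ref{pr:integral} holds. We obtain a polynomial
\[
f_{Y'}(t)=t^m+a_1t^{m-1}+\dots+a_m,\qquad a_i\in\mathfrak I^{\kappa i},
\]
independent of $w$, such that $f_{Y'}(e)\in\mathcal A(Y)$ restricts to zero on $Y'$.

If one class vanishes on a smooth closed subvariety and another vanishes on its complement, then their product is zero, by the Gysin sequence and the projection formula. So the product $f$ of all the $f_{Y'}$ satisfies $f(e)=0$ in $\mathcal A(Y)$. The polynomial $f$ has the same shape as its factors; call its degree $m$ again. Induction on $r$ gives
\[
e^r\in\mathfrak I^{\kappa(r-m)}\mathcal A(Y)\qquad\text{for }r\ge m.
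\]

Put $C_2=\kappa m+h^2$. There is nothing to prove for $r\le m$, so suppose $s=\kappa(r-m)>0$. Each monomial of degree $s$ in the $x_i$ is the top Chern class of a globally generated bundle of rank $s$ on $\St_w/\Delta$. It vanishes away from the zero locus of a general section, which has codimension at least $s$. Let $\Gamma\subset\Gr_w$ be the closure of the image of these finitely many zero loci. It has codimension at least $s-h^2$. Over its complement, $e^r$ pulls back to zero along $(Y\times\St_w)/\Delta\to X_w$. This map is an iterated affine bundle over a flag bundle, so pullback along it is injective over any open subset of $X_w$.
\end{proof}

\subsection*{The stable Euler class}

Let $P$ be a vector bundle on a smooth variety $U$. The zero section gives a map $a_P\colon\one_U\to\Th(P)$ in $\SH(U)$, the \emph{stable Euler class} of $P$. By adjunction, it is also a map $U^{-P}\to\one$ in $\SH(k)$, where $U^{-P}$ is the Thom spectrum of $-P$.

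\begin{lemma}\label{lem:filtration}
Suppose $U$ is covered by open sets $U_1,\dots,U_L$ on each of which $e(P)=0$. Then, for $N\ge1$, the stable Euler class of $P^{L+N-1}$ factors through $I^N\to\one$.
\end{lemma}
\begin{proof}
We work in $\SH(U)$. Say that $a^i$ \emph{kills} $E$ if the map $a_P^{\wedge i}\wedge E$ is zero. If $a^i$ and $a^j$ kill the outer terms of a cofibre sequence, then $a^{i+j}$ kills the middle term.

The open sets $U_1\cup\dots\cup U_i$ define a filtration of $\one_U$ with $L$ graded pieces. By Zariski excision, the $i$-th has the form $(\iota_i)_\sharp E_i$, where $\iota_i\colon U_i\to U$ is the inclusion. The cofibre $\one/I^N$ has a filtration with the $N$ graded pieces $\MGL\wedge I^s$, for $0\le s<N$. The smash product of these two filtrations is a filtration of $\one/I^N$ with $L+N-1$ graded pieces, each a sum of objects
\[
(\iota_i)_\sharp(E_i\wedge\MGL\wedge I^s).
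\]
Over $U_i$, the $\MGL$-module map $a_P\wedge\MGL$ is zero, since the Thom isomorphism identifies it with $e(P)$. By the projection formula, $a$ kills each graded piece. So $a^{L+N-1}$ kills $\one/I^N$. In particular, the composite $\one_U\to\Th(P^{L+N-1})\to\Th(P^{L+N-1})\wedge\one/I^N$ is zero, as required.
\end{proof}

\begin{proposition}\label{pr:stable}
Let $0<\lambda<\kappa(Y,Q)$. There are positive integers $r,c,w$ with $c>\lambda r$, and an invariant open subset $O\subset\St_w$ defined over $\Q$, such that $\Mat_{h\times w}\sm O$ has codimension at least $c$ and the stable Euler class of $Q^r$ on $(Y\times O)/G$ is zero.
\end{proposition}
\begin{proof}
Choose an integer $\kappa$ with $\lambda<\kappa\le\kappa(Y,Q)$, and take $C_2$ from Proposition \ref{pr:support}. Choose $r_0$ so large that $c_0=\kappa r_0-C_2$ exceeds $\lambda r_0$. Then choose $\epsilon>0$ with $c_0>\lambda r_0(1+\epsilon c_0)$, and take $C_1$ from Theorem \ref{th:vanishing} for $y$ and $\epsilon$. For a large integer $L$, put
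\[
c=Lc_0-y,\qquad N=\lceil\epsilon Lc_0+C_1\rceil,\qquad r=r_0(L+N-1),\qquad w=c+h.
\]
As $L\to\infty$, the ratio $c/r$ tends to $c_0/(r_0(1+\epsilon c_0))$. Fix $L$ with $c>\lambda r$. Write $X=X_w$ and $P=Q^r$, and let $\rho$ be the rank of $P$.

The class $e(Q^{r_0})$ vanishes over the complement of a closed set $\Gamma\subset\Gr_w$ of codimension at least $c_0$. The group $\GL_w$ acts compatibly on $X$ and $Q$, and transitively on $\Gr_w$. By Kleiman's transversality theorem, $L$ general translates $g_i\Gamma$ meet in codimension at least $Lc_0$. Put $U=X\sm\pi^{-1}(\bigcap_ig_i\Gamma)$. Lemma \ref{lem:filtration}, applied to $Q^{r_0}$, shows that the stable Euler class $U^{-P}\to\one$ factors through $I^N$.

We have no control over the size of $U^{-P}$, so we move to a different open set. Let $O\subset\St_w$ be the preimage of the union of the Schubert cells of codimension less than $c$. It is open and defined over $\Q$. Its complement in $\Mat_{h\times w}$ has codimension at least $\min(c,w-h+1)=c$. Put $X'=(Y\times O)/G\subset X$.

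Over a Schubert cell $\A^i$, the space $X$ is $Y\times\A^i$, and $Q$ is pulled back from $Y$. Stratify $Y$ by smooth irreducible affine varieties $S$ on which $Q$ and the normal bundle are trivial. This stratifies $X'$ by varieties $S\times\A^i$ on which $P$ and the normal bundle are trivial. If $j$ is the codimension of such a stratum, then $j+\dim S<c+y=Lc_0$. By homotopy purity, $(X')^{-P}$ has a finite filtration with graded pieces
\begin{equation}\label{eq:pieces}
S_+\{j-\rho\},\qquad\dim S\le y,\qquad j+\dim S<Lc_0.
\end{equation}
In particular, it has size $(y,Lc_0)$.

Similarly, a sufficiently fine stratification of $X\sm U$ gives the cofibre $X^{-P}/U^{-P}$ a finite filtration with graded pieces $S'_+\{j'-\rho\}$, where $j'\ge Lc_0$. By \eqref{eq:pieces} and (f), every map from $(X')^{-P}$ to this cofibre is zero. Hence $(X')^{-P}\to X^{-P}$ factors through $U^{-P}$. The stable Euler classes on $X'$ and $U$ are both restrictions of the one on $X$, so the class on $X'$ also factors through $I^N$. It is zero by Theorem \ref{th:vanishing}.
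\end{proof}

\subsection*{From Euler classes to sections}

We need not be in a stable range, so the vanishing of a stable Euler class does not directly give a section. The next result shows that the cost of destabilizing is paid only once.

\begin{proposition}\label{pr:unstable}
Let $V=\Mat_{h\times w}$, and let $O\subset\St_w$ be an invariant open subset whose complement $Z\subset V$ has codimension at least $c$. Suppose the stable Euler class of $Q^r$ on $(Y\times O)/G$ is zero. Then there is $r'$ such that $(r'+Lr,Lc)$ is admissible, with witness $(V^L,Z^L)$, for every $L\ge1$.
\end{proposition}
\begin{proof}
Write $\mathcal H(S)$ for the unstable motivic homotopy $\infty$-category over $S$. Let $P_1$ and $P_2$ be vector bundles on $S$. The open cover of $(P_1\oplus P_2)^\circ$ by $P_1^\circ\times_SP_2$ and $P_1\times_SP_2^\circ$ identifies it in $\mathcal H(S)$ with the join of $P_1^\circ$ and $P_2^\circ$. If $P_1^\circ$ is pointed by a section, this join is the cofibre of $P_1^\circ\wedge(P_2^\circ)_+\to P_1^\circ$. Thus
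\begin{equation}\label{eq:join}
(P_1\oplus P_2)^\circ\simeq P_1^\circ\wedge\Th(P_2),
\end{equation}
and the inclusion of $P_1^\circ$ corresponds to its smash product with the zero section $S^0\to\Th(P_2)$.

Let $J$ be a Jouanolou device for $(Y\times O)/G$. The map $S^0\to\Th(Q^r)$ is stably null over $J$. Since $S^0$ is compact, it becomes null as a map of pointed spaces after smashing with $\Th(\mathcal O^u)$ for some $u$ \cite[Theorem 5.2]{Voe98}. By Serre's splitting theorem, there is $r'$ such that $Q^{r'}$ has a trivial summand of rank $u+1$ on $J$. For $j\ge r'$, formula \eqref{eq:join} shows that $(Q^j)^\circ$ is pointed and has $\Th(\mathcal O^u)$ as a smash factor. Applying \eqref{eq:join} again, we find that over $J$
\begin{equation}\label{eq:null}
\text{the inclusion $(Q^j)^\circ\to(Q^{j+r})^\circ$ factors through the final object, for all $j\ge r'$.}
\end{equation}

Now let $S$ be a Jouanolou device for $(Y\times(V^L\sm Z^L))/G$, which is an open subvariety of $X_{Lw}$. The $L$ closed subsets of $S$ on which the successive $V$-components lie in $Z$ have empty intersection. Choose functions $f_i$ vanishing on them with $\sum_if_i=1$, and put $S_i=\{f_i\ne0\}$. Each $S_i$ is affine and maps to $(Y\times O)/G$, compatibly with $Q$. This map lifts to $J$, so \eqref{eq:null} holds over each $S_i$.

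We claim that $(Q^{r'+ir})^\circ$ has a section in $\mathcal H(S_1\cup\dots\cup S_i)$. This is vacuous for $i=0$. Suppose we have a section of $(Q^j)^\circ$ over $S_1\cup\dots\cup S_{i-1}$, where $j=r'+(i-1)r$, and push it into $(Q^{j+r})^\circ$. Over $S_i$, the factorization \eqref{eq:null} provides another section of $(Q^{j+r})^\circ$, together with a homotopy between the two sections on the overlap. They glue by Zariski descent, which proves the claim.

Put $P=Q^{r'+Lr}$, of rank $\rho$ say. We have shown that $P^\circ\to S$ has a section in $\mathcal H(S)$, hence in $\mathcal H(k)$. The pullback of $P$ to $P^\circ$ has a nowhere vanishing section, so its classifying map $P^\circ\to B\GL_\rho$ factors through $B\GL_{\rho-1}$ in $\mathcal H(k)$. The same is therefore true of $S\to B\GL_\rho$. On a smooth affine variety, $\A^1$-homotopy classes of maps to $B\GL_\rho$ are in bijection with isomorphism classes of vector bundles of rank $\rho$, for every $\rho$ \cite{AHW17}. So $P$ has a trivial summand of rank $1$ on $S$. Every map from an affine scheme to $(Y\times(V^L\sm Z^L))/G$ lifts to $S$, and the result follows.
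\end{proof}

\section{The general case and the proof of Theorem \ref{th:main}}\label{sec:general}

The field $k$ is once more an arbitrary field of characteristic $0$.

\begin{proof}[Proof of Theorem \ref{th:admissible}]
Choose an invariant stratification of $Y$ whose strata are smooth and equidimensional, with $Q$ of constant rank on each. Passing to a stratum does not decrease $\kappa$. If the theorem holds for the strata, then after taking multiples we find one pair $(r,c)$, with $c>\lambda r$, that is admissible for all of them. Lemma \ref{lem:strata}, with $L$ large, then gives the theorem for $Y$. So we may assume that $Y$ is smooth and equidimensional and that $Q$ has constant rank.

Embed $G$ in $\GL_h$ and replace $Y$ by $\GL_h\times^GY$. This changes neither the stack $[Y/G]$ nor $\kappa$, and a witness for $\GL_h$ restricts to a witness for $G$. So we may assume that $G=\GL_h$.

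The data are defined over a finitely generated subfield $k_0\subset k$. The value of $\kappa$ over $k_0$ is at least its value over $k$, and a pair admissible over $k_0$ is admissible over $k$. So we may assume that $k$ is finitely generated, and embed $\bar k$ in $\C$.

Over $\bar k$, Propositions \ref{pr:stable} and \ref{pr:unstable}, with $L$ large, give an admissible pair $(r,c)$ with $c>\lambda r$. Its witness $(V,Z)$ is defined over $\Q$, and $(Y\times(V\sm Z))/G$ is a $k$-variety. Let $J$ be a Jouanolou device for this variety. The bundle $Q^r$ has a nowhere vanishing section on $J_{\bar k}$, hence on $J_{k'}$ for some finite Galois extension $k'/k$. Then $(r,c)$ is admissible over $k'$. Lemma \ref{lem:galois} gives an admissible pair over $k$ with the same ratio.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $\kappa=\kappa(A)$. Theorem \ref{th:admissible} and Proposition \ref{pr:linear} give $\limsup\gamma_A(d)/d\le1/\lambda$ for every $\lambda$ with $0<\lambda<\kappa$. It remains to prove the lower bound, for which we may assume $\kappa<\infty$ and $d>n$.

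Choose $A'$ and $H$ with $\ell_H(W)=\kappa$, where $W=\bar A/A'$. Since $H\subset\GL_n$, its character group can be generated by $n$ elements. Put $r=\lfloor(d-n-1)/\kappa\rfloor$, so that $r+1\ge(d-n)/\kappa$. We need a form that cannot be generated by $r$ elements. If $r=0$, then $A$ itself will do, because $\bar A$ has a proper subalgebra.

If $r\ge1$, then Proposition \ref{pr:lower} gives an $H$-torsor $T$ over a smooth affine $\bar k$-variety of dimension at most $\kappa r+n+1\le d$. The form ${}^T\bar A$ has the subalgebra ${}^TA'$, with quotient ${}^TW$. The images in ${}^TW$ of any $r$ elements of ${}^T\bar A$ have a common zero. At that point the elements lie in a proper subalgebra of the fibre, so they do not generate. The example descends to a smooth affine variety over a finite extension of $k$, and this is also a smooth affine $k$-variety.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:modules}]
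Take $Y=\Spec k$ and $Q=W$. If $(r,c)$ is admissible, then Lemmas \ref{lem:avoid} and \ref{lem:strata} give $u_W(d)\le r(\lfloor d/c\rfloor+1)$. So the upper bound follows from Theorem \ref{th:admissible}. For the lower bound, extend the structure group of the torsor in Proposition \ref{pr:lower} from $H$ to $G$, and descend to a finite extension of $k$ as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:line}]
An invertible module is generated by $r$ elements exactly when the sum of $r$ copies of it has a unimodular element. The modules $\mathcal L^{\otimes p^b}$ in question are the twists of the character $p^b$ of $\mu_{p^a}$. This character is trivial on the subgroup $\mu_{p^j}$ if $j\le b$. If $j>b$, then \eqref{eq:recursion} gives $\ell(p^b)=p^b$ in $\Z/p^j$. Now apply Theorem \ref{th:modules}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:criterion}]
By Theorem \ref{th:main}, condition (2) says that $\kappa(A)=n-\nmax$. This means that there are $A'$ and $H$ such that $\dim A'=\nmax$ and $\ell(\psi)=1$ for every weight $\psi$ of $\bar A/A'$. If $H$ is a torus, we may replace it by its $p$-torsion subgroup for a large $p$. When the character group $M$ has nontrivial $p$-torsion, \eqref{eq:recursion} shows that $\ell(\psi)=1$ if and only if $\psi\notin pM$, that is, if and only if $\psi$ is nontrivial on the $p$-torsion subgroup of $H$. So (2) and (3) are equivalent.

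Clearly (1) implies (2). Conversely, the non-generating tuples in $A^r$ form a closed subset of codimension at least $r(n-\nmax)-\dim Y_A$. By Lemma \ref{lem:avoid}, it follows that $\gamma_A(d)\le d/(n-\nmax)+O(1)$. If (2) holds, then Theorem \ref{th:main} supplies the matching lower bound.
\end{proof}

We end with the examples promised in the introduction.

\begin{example}\label{ex:classical}
In each of the following cases, $\kappa(A)=n-\nmax$, so that $\gamma_A(d)=d/\kappa(A)+O(1)$.
\begin{itemize}
\item For $A=k^n$ with $n\ge2$, we have $\kappa=1$. Take a transposition and its fixed subalgebra.
\item For $A=\Mat_{s\times s}(k)$ with $s\ge2$, we have $\kappa=s-1$. By Burnside's theorem, the stabilizer of a line is a proper subalgebra of largest dimension. A maximal torus preserving the line has no zero weight on the quotient.
\item For the split octonions, $\nmax=6$ and $\kappa=2$. In Zorn's vector matrix model there is a $6$-dimensional subalgebra spanned by weight vectors of the standard maximal torus, and it contains the zero weight space.
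\item For an absolutely simple Lie algebra, $\kappa$ is the least codimension of a proper parabolic subalgebra of $\bar A$; for $E_8$ this is $57$. Indeed, by Borel's fixed point theorem, some subalgebra of dimension $\nmax$ is normalized by a Borel subgroup. It equals its normalizer, by simplicity and maximality, so it is parabolic. A maximal torus then has no zero weight on the quotient.
\end{itemize}
\end{example}

\begin{example}\label{ex:exotic}
Let $A$ have basis $1,u,v_1,v_2,v_3$, with dual basis denoted by stars, and let $V$ be the span of the $v_i$. Give $A$ the following operations: the constant $1$, the projection onto $ku$, all endomorphisms of $V$ extended by zero on $1$ and $u$, and the two maps
\[
(a,b)\mapsto u^*(a)u^*(b)\cdot1,\qquad(a,b,c)\mapsto u^*(a)v_1^*(b)v_1^*(c)\cdot1.
\]
An automorphism fixes $1$, multiplies $V$ by a scalar $z$, and multiplies $u$ by a scalar $z'$, subject to $z'^2=z'z^2=1$. So $\Aut(A)=\mu_4$.

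The proper subalgebras are $k1$, $k1\oplus ku$ and $k1\oplus V$, of codimensions $4$, $3$ and $1$. For the last of these, the quotient is the character $2\in\Z/4$. It is trivial on $\mu_2$, and $\ell(2)=2$ for $\mu_4$. Thus $n-\nmax=1$, the least value obtained from the subgroup $\mu_2$ is $3$, and
\[
\kappa(A)=2,\qquad\gamma_A(d)=\frac d2+o(d).
\]
\end{example}

\end{document}
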